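\documentclass{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\title{Restriction and Decoupling for arbitrary convex hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Carbery, H\"anninen and Valdimarsson applied their factorisation theory to Fourier extension operators of smooth curved hypersurfaces. We study multilinear and linear extension estimates on {\em arbitrary} convex hypersurfaces, with constants which do not depend on the hypersurface.

\medskip\noindent
For every convex body in $\R^3$ we prove the affine Stein--Tomas estimate up to the endpoint: the extension operator for affine surface measure maps $L^2$ to $L^q$ for all $q>4$. We also go beyond that range, obtaining $L^\infty\to L^q$ for $q>7/2$. For every convex body in $\R^n$ we prove $\ell^2$ decoupling into Macbeath regions for $2\le p\le 2n/(n-1)$.

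\medskip\noindent
No smoothness, curvature or finite-type hypothesis is made. The proofs use a multilinear inequality which depends only on Fourier supports, and a two-step reduction of dimension for Macbeath regions.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In \cite{CHV}, Carbery, H\"anninen and Valdimarsson showed that bounds for geometric means of general linear operators can be disentangled into weighted bounds for the separate operators. Their motivating example is the multilinear restriction problem, which they pose for smooth hypersurfaces of nonvanishing curvature. Multilinear estimates are valued for their linear consequences, and they rest on transversality rather than curvature. In this paper we use them to prove linear estimates where no curvature or smoothness is available.

\medskip\noindent
Let $\Omega\subset\R^n$ be a convex body, by which we mean a nonempty bounded open convex set. Its boundary has a Gauss curvature $\mathcal K$ almost everywhere, and its {\bf affine surface measure} is ${\rm d}\lambda=\mathcal K^{1/(n+1)}{\rm d}S$. On the graph of a convex function $\phi$ this is $(\det D^2\phi)^{1/(n+1)}{\rm d}\xi$, where $D^2\phi$ is the Alexandrov Hessian. Sj\"olin \cite{Sj} proved the sharp restriction theorem for this measure on $C^2$ convex plane curves, with a constant independent of the curve. The search for a universal theorem of the same kind for surfaces is the affine restriction problem; see Carbery and Ziesler \cite{CZ}.

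\medskip\noindent
{\bf Basic Question.} For which $p$ and $q$ is there a constant $C$ such that
\begin{equation}\label{ext}
\|\widehat{f\,{\rm d}\lambda}\|_{L^q(\R^3)}\le C\|f\|_{L^p(\lambda)}
\end{equation}
for every convex body $\Omega\subset\R^3$ of volume $1$?

\medskip\noindent
The sphere shows that $q>3$ and $q\ge 2p'$ are necessary. The usual proof of the Stein--Tomas theorem does not apply, because the decay estimates it needs fail for flat convex surfaces \cite{CZ}. Results are known for classes of surfaces of revolution \cite{CKZ}, under a bounded multiplicity hypothesis \cite{Ob}, and for smooth surfaces, with constants depending on the smoothness \cite{Li}. For a fixed smooth surface of positive curvature, the full range $q>3$ has recently been announced \cite{OA}. Our first result answers the question, up to the endpoint, for $p\le2$.

\begin{thm}[Uniform affine restriction]\label{A}
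Suppose that $1<p\le\infty$ and
$$\frac1q<\min\Big\{\frac1{2p'},\ \frac27-\frac1{14p}\Big\}.$$
Then \eqref{ext} holds for every convex body of volume $1$ in $\R^3$, with $C$ depending only on $p$ and $q$. In particular it holds for $p=2$, $q>4$, and for $p=\infty$, $q>7/2$.
\end{thm}

The main ingredient is a decoupling theorem, which we prove in all dimensions. For $\xi\in\Omega$ let
$$M(\xi)=M_\Omega(\xi)=\{y:\ \xi+y\in\Omega,\ \xi-y\in\Omega\}.$$
The sets $\xi+M(\xi)$ are the {\bf Macbeath regions} of $\Omega$ \cite{ELR}. For the ball, the region at depth $\delta$ is the familiar $\delta^{1/2}\times\dots\times\delta^{1/2}\times\delta$ slab. In general the regions adapt to flat pieces, edges and corners on all scales. The {\em spectrum} of a function is the support of its Fourier transform. Put $c_n=10^{3-5n}$.

\begin{thm}[Decoupling for convex bodies]\label{B}
Suppose that $\Omega\subset\R^n$ is a convex body, $0<\delta<1/2$, and $2\le p\le 2n/(n-1)$. Let $\xi_\nu\in\Omega$ be finitely many points with $M(\xi_\nu)\supseteq\delta(\Omega-\Omega)$, such that the regions $\xi_\nu+c_nM(\xi_\nu)$ are disjoint. If $f_\nu\in L^p(\R^n)$ has spectrum in the $\nu$th region, then for every $\eps>0$
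$$\Big\|\sum_\nu f_\nu\Big\|_p\le C_{n,p,\eps}\,\delta^{-\eps}\Big(\sum_\nu\|f_\nu\|_p^2\Big)^{1/2}.$$
\end{thm}

For the ball this is a theorem of Bourgain \cite{Bo}, which Bourgain and Demeter \cite{BD} extended to the sharp range $p\le2(n+1)/(n-1)$. Arbitrary convex curves in the plane are treated in \cite{SZ,Roy}, and smooth surfaces in $\R^3$ in \cite{LY,GMO}. We know of no earlier decoupling theorem for all convex hypersurfaces when $n\ge3$.

\medskip\noindent
Here is a consequence for $\Lambda(p)$ constants.

\begin{cor}\label{C}
Let $V$ be the set of vertices of a convex polytope with vertices in $\mathbb Z^n\cap[-N,N]^n$, where $N\ge2$. For $2\le p\le2n/(n-1)$ and $\eps>0$,
$$\Big\|\sum_{v\in V}a_ve^{iv\cdot x}\Big\|_{L^p(\mathbb T^n)}\le C_{n,p,\eps}N^\eps\|a\|_{\ell^2}.$$
\end{cor}

\begin{remark}
These results stop short of what one expects to be true. We do not reach the critical line $q=2p'$ or the range $3<q\le7/2$ in Theorem~\ref{A}. Nor do we reach the range $2n/(n-1)<p\le2(n+1)/(n-1)$ in Theorem~\ref{B}.
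\end{remark}

\subsection{Multilinear restriction and factorisation}
The multilinear restriction theorem of Bennett, Carbery and Tao \cite{BCT} assumes $C^2$ regularity, and its constant depends on second derivatives. We need a version free of this dependence. Combined with \cite{CHV}, it gives the following.

\begin{cor}[Factorisation for convex hypersurfaces]\label{D}
Let $\phi_1,\dots,\phi_n$ be convex $A$-Lipschitz functions on the unit ball of $\R^{n-1}$. Suppose that $|\det((-v_j,1))_{j=1}^n|\ge1/A$ whenever $v_j$ is a subgradient of $\phi_j$ for each $j$. Put $\cE_jf(x,t)=\int e^{i(x\cdot\xi+t\phi_j(\xi))}f(\xi)\,{\rm d}\xi$. Then for $R\ge1$ and $\eps>0$,
\begin{equation}\label{mr}
\int_{B_R}\prod_{j=1}^n|\cE_jf_j|^{2/(n-1)}\le C_{n,A,\eps}R^\eps\prod_{j=1}^n\|f_j\|_2^{2/(n-1)}.
\end{equation}
Consequently, for each nonnegative $G$ of norm $1$ in $L^n(B_R)$ there are nonnegative $g_j$ with $\prod_jg_j^{1/n}\ge G$ and $\int_{B_R}|\cE_jf|^2g_j\le C_{n,A,\eps}R^\eps\|f\|_2^2$.
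\end{cor}

In the Appendix we show that \eqref{mr} fails by a power of $R$ if the $\phi_j$ are merely Lipschitz and transversal. We do not address the removal of $R^\eps$ from \eqref{mr}. The route to it discussed in \cite{CHV} passes through the Mizohata--Takeuchi conjecture, which is now known to be false \cite{Ca,CF}.

\subsection{Structure of the paper}
We follow the broad--narrow method of Bourgain and Guth \cite{BG}, in the form used in \cite{Bo,BD}. Section~\ref{smult} contains the multilinear estimate, and Section~\ref{sgeo} the convex geometry.

\medskip\noindent
The main new step is in Section~\ref{snarrow}. On a general convex hypersurface, the caps whose normals lie near a hyperplane need not correspond boundedly to the caps of a lower-dimensional projection, since a flat face has a boundary of its own. We show that two successive applications of lower-dimensional decoupling recover the original caps. Theorems~\ref{B} and~\ref{A} are then proved in Sections~\ref{sdec} and~\ref{sres}.

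\medskip\noindent
Throughout, $d=n-1$ and $\BB$ is the open unit ball. Implicit constants may depend on the dimension and the Lebesgue exponents. Other dependences are shown by subscripts or stated.

\section{A multilinear inequality from Fourier supports}\label{smult}

Fix a function $\omega\sim(1+|x|)^{-2n}$ on $\R^n$ with spectrum in $\BB$. For instance, convolve $(1+|x|)^{-2n}$ with a nonnegative Schwartz function of small spectrum. Put $\omega_r=r^{-n}\omega(\cdot/r)$. Then $\omega_r*\omega_s\sim\omega_s$ for $r\le s$, and for $\rho\ge0$,
\begin{equation}\label{harn}
\rho*\omega_r(x)\lesssim(1+|x-y|/r)^{2n}\,\rho*\omega_r(y).
\end{equation}
If $u$ and $\rho\ge0$ have spectrum in $A\BB$, the reproducing formula gives $|u|^2\lesssim_A|u|^2*\omega$ and $\rho\lesssim_A\rho*\omega$.

\medskip\noindent
The next proof is the Loomis--Whitney iteration of Guth \cite{Gu} and Bejenaru \cite{Be}. We apply it directly to nonnegative functions, which removes any need for regularity.

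\begin{prop}\label{mult}
Let $n\ge2$, $A\ge1$, $\eps>0$ and $1/n\le a\le1/(n-1)$. There is $\kappa_0=\kappa_0(n,A,\eps)>0$ with the following property. Suppose that $|\nu_j|\le A$, $|\det(\nu_1,\dots,\nu_n)|\ge1/A$ and $R\ge1$. Suppose that $\rho_j\ge0$ is bounded, with spectrum in
$$\{\zeta:\ |\zeta|\le A,\ |\zeta\cdot\nu_j|\le\kappa_0|\zeta|+A/R\}.$$
Then
\begin{equation}\label{m1}
\int\prod_j\rho_j^a\lesssim_{A,\eps}R^\eps\int\prod_j(\rho_j*\omega_R)^a,
\end{equation}
and for every $z$,
\begin{equation}\label{m2}
\int_{B(z,2R)}\prod_j\rho_j^a\lesssim_{A,\eps}R^{n+\eps}\prod_j\big(\rho_j*\omega_R(z)\big)^a.
\end{equation}
\end{prop}

\begin{proof}
After a linear change of variables we may take $\nu_j=e_j$. The spectral condition becomes $|\zeta|\le A'$ and $|\zeta_j|\le A'\kappa_0|\zeta|+A'/R$, where $A'=A'(n,A)$. Let $L\ge2$ and $\kappa_0\le1/(A'L)$. Write $\rho_j^r=\rho_j*\omega_r$.

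Suppose that $A'Lr\le R$. Then $\rho_j^r$ has spectrum in $|\zeta_j|\le2/(Lr)$. So the reproducing formula in the $j$th variable gives
$$\rho_j^r(x)\lesssim h_j(x):=\frac1{Lr}\int\rho_j^r(x+se_j)\Big(1+\frac{|s|}{Lr}\Big)^{-2n}{\rm d}s.$$
On a cube $Q$ of side $Lr$, the function $h_j$ is comparable to one which is independent of $x_j$. Its mean over $Q$ is $\lesssim\rho_j^{Lr}(z)$ for every $z\in Q$. The Loomis--Whitney and H\"older inequalities therefore give
$$\int_Q\prod_j(\rho_j^r)^a\le C_0\int_Q\prod_j(\rho_j^{Lr})^a,$$
with $C_0$ depending only on $n$. Choose $L$ so that $C_0\le L^\eps$. Summing over $Q$ and iterating from $r=1$ proves \eqref{m1}.

For \eqref{m2}, apply \eqref{m1}, with $5A$ in place of $A$, to $\rho_j(x)\,\omega((x-z)/R)^2$. Since $\omega(y)^2\omega(x-y)\lesssim\omega(y)\omega(x)$, the convolution of this function with $\omega_R$ is $\lesssim\omega((x-z)/R)\,\rho_j*\omega_R(z)$. Finally, $\omega^{na}$ is integrable.
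\end{proof}

Convexity enters through one observation. Let $\tau\subset\R^d$ be a cube of side $\kappa$ and centre $v_\tau$. Let $\phi_\tau$ be the supremum of some supporting affine functions of $\phi$ whose slopes lie in $\tau$. Then $\phi_\tau(\xi)-v_\tau\cdot\xi$ is $d\kappa$-Lipschitz. Hence, if $u$ has spectrum within vertical distance $\delta$ of the graph of $\phi_\tau$, then
\begin{equation}\label{cone}
|u|^2\text{ has spectrum in }\{\zeta:\ |\zeta\cdot\nu_\tau|\le d\kappa|\zeta|+2\delta\},\qquad\nu_\tau=(-v_\tau,1).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{D}]
Split each $f_j$ according to the cube of side $\kappa$ which contains $\nabla\phi_j$, where $\kappa=\kappa(n,A,\eps)$ is small. Apply \eqref{cone} and \eqref{m2} to each $n$-tuple of pieces. Plancherel's theorem at fixed $t$ gives $|\cE_jf|^2*\omega_R\lesssim R^{-d}\|f\|_2^2$, and \eqref{mr} follows. The second assertion is then \cite[Theorem 1.7]{CHV}, with $\alpha_j=1/n$, $r_j=2$ and $q=2n/(n-1)$.
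\end{proof}

\section{Sections and Macbeath regions}\label{sgeo}

\subsection{Sections}
Let $\phi$ be a convex function on a convex body in $\R^m$, extended by $+\infty$ outside it. For $\xi$ in the domain and $H>0$, the {\bf section} of height $H$ is the symmetric convex set
$$P(\xi,H)=\{y:\ \Delta(\xi,y)<H\},\qquad\Delta(\xi,y)=\phi(\xi+y)+\phi(\xi-y)-2\phi(\xi).$$
If $\phi=0$ on $\Omega$, then $P(\xi,H)=M_\Omega(\xi)$. So what we say about sections applies also to Macbeath regions. For $0\le t\le1$ we have $\Delta(\xi,ty)\le t\Delta(\xi,y)$, and hence
\begin{equation}\label{height}
tP(\xi,H)\subseteq P(\xi,tH)\subseteq P(\xi,H).
\end{equation}
For every affine function $\ell$ supporting $\phi$ at $\xi$,
\begin{equation}\label{flat}
0\le(\phi-\ell)(\xi+y)\le\Delta(\xi,y).
\end{equation}

\begin{lem}\label{slow}
If $\xi'\in\xi+\frac14P(\xi,H)$, then $\frac14P(\xi,H)\subseteq P(\xi',H)\subseteq4P(\xi,H)$.
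\end{lem}

\begin{proof}
Write $\xi'=\xi+z$. If $y\in\frac14P(\xi,H)$, then \eqref{flat} gives $\Delta(\xi',y)\le\Delta(\xi,z+y)+\Delta(\xi,z-y)<H$.

For the other inclusion, note that $\xi\pm y/2$ is the midpoint of $\xi'\pm y$ and $\xi-z$. Hence $\Delta(\xi,y/2)\le\frac12\Delta(\xi',y)+\Delta(\xi,z)$, which is less than $H$ when $y\in P(\xi',H)$.
\end{proof}

Fix $H$ and let $0<a\le1/4$. Call $\xi+aP(\xi,H)$ the $a$-{\em cell} of $\xi$. A set of points is $a$-{\bf separated} if its $a$-cells are disjoint. If the $a$-cells of $\xi$ and $\xi'$ meet, Lemma~\ref{slow} gives $P(\xi',H)\subseteq16P(\xi,H)$ and $\xi'\in\xi+17aP(\xi,H)$. This has two consequences.
\begin{itemize}
\item {\em Nets.} The $a$-cells of a maximal $(a/100)$-separated subset of a set $E$ cover $E$.
\item {\em Packing.} In an $a$-separated set, each $\frac14$-cell meets $O_a(1)$ others, by comparing volumes. So the set is a union of $O_a(1)$ subsets which are $\frac14$-separated.
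\end{itemize}
In particular, Theorem~\ref{B} implies the same statement for $a$-separated points, with a constant depending also on $a$.

\begin{lem}\label{count}
Let $\Omega\subset\R^m$ be a convex body, $m\ge2$. Suppose that the points $\xi_\nu\in\Omega$ are $a$-separated and that $M(\xi_\nu)\supseteq\delta(\Omega-\Omega)$, where $\delta<1/2$. Then
$$\sum_\nu|M(\xi_\nu)|^{\frac{m-1}{m+1}}\lesssim_a\log(1/\delta)\,|\Omega|^{\frac{m-1}{m+1}}.$$
\end{lem}

\begin{proof}
We may assume that $|\Omega|=1$. We use the bound of B\'ar\'any and Larman \cite{BL} for the wet part of a convex body of volume $1$:
$$|\{\xi\in\Omega:|M(\xi)|\le v\}|\le C_mv^{2/(m+1)}.$$
The $a$-cells of the points with $v/2<|M(\xi_\nu)|\le v$ are disjoint, and they lie in $\{|M|\le4^mv\}$. So there are $O_a(v^{-(m-1)/(m+1)})$ of them. Only $O(\log(1/\delta))$ dyadic values of $v$ occur.
\end{proof}

\subsection{Boxes and normalisation}
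From now on $n\ge2$, $\phi$ is a function of $d$ variables, and $c=c_n=10^{-5}c_d$. At each point $\xi$ choose a supporting affine function $\ell_\xi$, and define the box
$$\Pi^t(\xi,H)=\{(\xi+y,s):\ y\in tcP(\xi,H),\ |s-\ell_\xi(\xi+y)|\le tH\}\subset\R^n.$$

Sections and boxes are covariant under affine changes of $\xi$, addition of affine functions to $\phi$, and multiplication of $\phi$ and $H$ by a common positive constant. By John's theorem, any given section can therefore be brought to the form $P_0=P(0,1)$, with
$$\BB\subseteq P_0\subseteq d\BB,\qquad\phi(0)=0,\qquad0\le\phi<1\text{ on }P_0.$$
We then call $\phi$ {\bf normalised}. Its subgradients on $U_0=\frac12P_0$ have length at most $2$. By \eqref{height} and Lemma~\ref{slow}, for $\xi\in\frac1{100}P_0$ and $H\le1$ we have
\begin{equation}\label{size}
\tfrac H4\BB\subseteq P(\xi,H)\subseteq4P_0.
\end{equation}

\section{Narrow and broad families}\label{snarrow}

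In this section $\phi$ is normalised, $K$ is large and $H=1/K$. We are given points $\xi_\sigma\in\frac1{100}P_0$ which are $(c/100)$-separated at height $H$. By \eqref{size} there are $O(K^d)$ of them. Write $P_\sigma=P(\xi_\sigma,H)$ and $\Pi_\sigma^t=\Pi^t(\xi_\sigma,H)$.

\subsection{Narrow families}
A set $\cS$ of indices is {\bf narrow} if there is an affine hyperplane in $\R^d$ such that, for each $\sigma\in\cS$, some subgradient of $\phi$ at some point of $\xi_\sigma+cP_\sigma$ lies within $H$ of that hyperplane.

\begin{prop}\label{narrow}
Assume Theorem~\ref{B} in dimension $d$, and let $\cS$ be narrow.
\begin{enumerate}
\item[(a)] If $2\le p\le2d/(d-1)$ and $g_\sigma\in L^p$ has spectrum in $\Pi_\sigma^{12}$, then
$$\Big\|\sum_{\sigma\in\cS}g_\sigma\Big\|_p\lesssim_\eps K^\eps\Big(\sum_{\sigma\in\cS}\|g_\sigma\|_p^2\Big)^{1/2}.$$
\item[(b)] If $d\ge2$, then
$$\sum_{\sigma\in\cS}(H|P_\sigma|)^{\frac{d-1}{d+1}}\lesssim\log^2K,\qquad\sum_{\text{all }\sigma}(H|P_\sigma|)^{\frac d{d+2}}\lesssim\log K.$$
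\end{enumerate}
\end{prop}

\begin{proof}
Rotate $\xi$ and subtract a linear function of bounded slope from $\phi$, so that the hyperplane is $\{v_d=0\}$. Put $\gamma=c_d/5$ and $\Lambda=1+12/\gamma$. Consider the convex body
$$\Omega_0=\{(\xi,s):\ \xi\in U_0,\ \phi(\xi)-\Lambda H<s<C\},$$
where $C$ is a large dimensional constant, and the points $z_\sigma=(\xi_\sigma,\phi(\xi_\sigma))$. By \eqref{flat} and \eqref{size},
\begin{equation}\label{box}
M_{\Omega_0}(z_\sigma)\supseteq\{(y,\nabla\ell_{\xi_\sigma}\cdot y+s):\ y\in\tfrac1{20}P_\sigma,\ |s|\le(\Lambda-1)H\}.
\end{equation}
Thus $\Pi^{12}_\sigma\subseteq z_\sigma+\gamma M_{\Omega_0}(z_\sigma)$, and $M_{\Omega_0}(z_\sigma)$ contains a ball of radius $\gtrsim H$. On the other hand, the $\xi$-projection of $M_{\Omega_0}(z_\sigma)$ lies in $2\Lambda P_\sigma$. So the $z_\sigma$ are $a$-separated in $\Omega_0$ for some $a\gtrsim1$. The second estimate in (b) now follows from \eqref{box} and Lemma~\ref{count}.

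\medskip\noindent
{\em Step 1: projection.} Let $\pi:\R^n\to\R^d$ delete the coordinate $\xi_d$, and let $\Omega_1=\pi\Omega_0$. Then $\pi M_{\Omega_0}(z)\subseteq M_{\Omega_1}(\pi z)$.

Choose a maximal $(\gamma/100)$-separated subset $\{\pi z_\Theta\}$ of $\{\pi z_\sigma:\sigma\in\cS\}$ in $\Omega_1$, and write $M_\Theta=M_{\Omega_1}(\pi z_\Theta)$. Divide $\cS$ into groups, also denoted by $\Theta$, so that $\pi z_\sigma\in\pi z_\Theta+\gamma M_\Theta$ for $\sigma\in\Theta$. By Lemma~\ref{slow}, the spectrum of $g_\Theta=\sum_{\sigma\in\Theta}g_\sigma$ projects into $\pi z_\Theta+c_dM_\Theta$.

Apply Theorem~\ref{B} to $\Omega_1$ for each fixed $x_d$, and then use Minkowski's inequality. This gives
\begin{equation}\label{st1}
\Big\|\sum_\Theta g_\Theta\Big\|_p\lesssim_\eps K^\eps\Big(\sum_\Theta\|g_\Theta\|_p^2\Big)^{1/2}.
\end{equation}

\medskip\noindent
{\em Step 2: each group lies in one nearly flat face.} Fix $\Theta$. Since $\cS$ is narrow, $\phi$ has a supporting function $\ell$ at a point of $\xi_\Theta+cP_\Theta$ with $|\partial_d\ell|\le H$. By Lemma~\ref{slow} and \eqref{flat}, $(\phi-\ell)(\xi_\Theta)\le H$.

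Let $\ell'$ be $\ell$ with its $\xi_d$ term removed, so that $|\ell-\ell'|\le dH$ on $U_0$. The affine function
$$L(\xi,s)=s-\ell'(\xi)+(\Lambda+d)H$$
is positive on $\Omega_0$ and factors through $\pi$. It is therefore at most $2L(z_\Theta)$ on $\pi z_\Theta+M_\Theta$. Since $L(z_\Theta)\lesssim H$, there is a dimensional constant $C_1$ such that
\begin{equation}\label{face}
0\le(\phi-\ell)(\xi_\sigma)\le C_1H\qquad(\sigma\in\Theta).
\end{equation}

Write $\bar\xi=(\xi_1,\dots,\xi_{d-1})$, and let $\bar M$ be the projection of $M_\Theta$ to these coordinates. Define the convex body
$$\Sigma_\Theta=\{\xi\in U_0:\ (\phi-\ell)(\xi)<(2C_1+1)H,\ \ \bar\xi\in\bar\xi_\Theta+\bar M\}\subset\R^d.$$
We claim that
\begin{equation}\label{comp}
\tfrac1{200}P_\sigma\subseteq M_{\Sigma_\Theta}(\xi_\sigma)\subseteq(4C_1+2)P_\sigma\qquad(\sigma\in\Theta).
\end{equation}
Indeed, let $y\in\frac1{200}P_\sigma$. The numbers $(\phi-\ell)(\xi_\sigma\pm y)$ are nonnegative, and by \eqref{face} their sum is less than $(2C_1+1)H$. Also $\xi_\sigma\pm y\in U_0$ by \eqref{size}. Finally, \eqref{box} and Lemma~\ref{slow} give $\bar y\in\frac4{10}\bar M$, while $\bar\xi_\sigma\in\bar\xi_\Theta+\gamma\bar M$. This proves the first inclusion. Conversely, if $\xi_\sigma\pm y\in\Sigma_\Theta$, then $\Delta(\xi_\sigma,y)<(4C_1+2)H$, and \eqref{height} gives the second.

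By \eqref{comp}, the points $\xi_\sigma$, $\sigma\in\Theta$, are $a$-separated in $\Sigma_\Theta$ for some $a\gtrsim1$. Their Macbeath regions contain balls of radius $\gtrsim H$. Moreover the $\xi$-projection of $\Pi^{12}_\sigma$ lies in $\xi_\sigma+c_dM_{\Sigma_\Theta}(\xi_\sigma)$.

Apply Theorem~\ref{B} to $\Sigma_\Theta$ for each fixed value of the last physical variable. We obtain
$$\|g_\Theta\|_p\lesssim_\eps K^\eps\Big(\sum_{\sigma\in\Theta}\|g_\sigma\|_p^2\Big)^{1/2}.$$
Together with \eqref{st1}, this proves (a).

\medskip\noindent
{\em Step 3: counting.} The symmetric convex set $M_\Theta$ contains a vertical segment of length $\gtrsim H$ through its centre. Hence $|M_\Theta|\gtrsim H|\bar M|\gtrsim H|\Sigma_\Theta|$. Put $\alpha=(d-1)/(d+1)$. Applying Lemma~\ref{count} first in each $\Sigma_\Theta$ and then in $\Omega_1$ gives
$$\sum_\Theta\sum_{\sigma\in\Theta}(H|P_\sigma|)^\alpha\lesssim\log K\sum_\Theta|M_\Theta|^\alpha\lesssim\log^2K.\qedhere$$
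\end{proof}

\subsection{The dichotomy}
Tile the space of slopes by cubes $\tau$ of side $\kappa\le H/(2d)$. Call an $n$-tuple of cubes {\bf transversal} if $|\det(\nu_{\tau_1},\dots,\nu_{\tau_n})|\ge(H/2)^d$.

Suppose that we are given bounded functions $g_{\sigma\tau}$ with spectrum in $\Pi^5_\sigma$. Suppose also that $g_{\sigma\tau}=0$ unless $\tau$ contains a subgradient of $\phi$ at a point of $\xi_\sigma+cP_\sigma$. Let $J=J(K,\kappa)\ge K$ bound the number of such pairs $(\sigma,\tau)$. Put
$$g_\sigma=\sum_\tau g_{\sigma\tau},\qquad g=\sum_\sigma g_\sigma,\qquad\rho_{\sigma\tau}=|g_{\sigma\tau}|^2*\omega.$$

Tile $\R^n$ by cubes $B$ of side $K$, with centres $x_B$. Let $\psi_B=\psi((\cdot-x_B)/K)$, where $\psi$ is a Schwartz function with $|\psi|\ge1$ on the unit cube. By \eqref{size}, we may take the spectrum of $\psi$ so small that $\psi_Bg_\sigma$ has spectrum in $\Pi_\sigma^6$.

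\begin{lem}\label{bn}
Let $2\le q<\infty$. For each $B$ there is a narrow set $\cS_B$ such that
$$\|g\|_{L^q(B)}\le\Big\|\sum_{\sigma\in\cS_B}\psi_Bg_\sigma\Big\|_q+\frac1J\max_{\sigma,\tau}\|\psi_Bg_{\sigma\tau}\|_q+C_{K,\kappa}\max\Big(\int_B\prod_{j=1}^n\rho_{\sigma_j\tau_j}^{q/2n}\Big)^{1/q}.$$
The last maximum is over all $\sigma_1,\dots,\sigma_n$ and all transversal $(\tau_1,\dots,\tau_n)$.
\end{lem}

\begin{proof}
Let $b=\max\|\psi_Bg_{\sigma\tau}\|_q$, which we may assume is positive. Call $(\sigma,\tau)$ significant if $\|\psi_Bg_{\sigma\tau}\|_q\ge b/J^2$.

Suppose first that the centres of all the cubes $\tau$ in significant pairs lie within $H/2$ of one hyperplane. Let $\cS_B$ consist of the $\sigma$ in significant pairs. This set is narrow, and the remaining $\sigma$ contribute at most $b/J$.

Otherwise we can choose $n$ significant pairs one at a time, so that each new centre is at distance more than $H/2$ from the affine span of the earlier ones. Their cubes are transversal, and
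$$\|g\|_{L^q(B)}\le Jb\le J^3\prod_j\|\psi_Bg_{\sigma_j\tau_j}\|_q^{1/n}.$$
Since $|g_{\sigma\tau}|^2\lesssim\rho_{\sigma\tau}$, \eqref{harn} gives $\|\psi_Bg_{\sigma\tau}\|_q\lesssim_K\inf_B\rho_{\sigma\tau}^{1/2}$. In this case take $\cS_B$ to be empty.
\end{proof}

\section{Decoupling}\label{sdec}

We prove Theorem~\ref{B} by induction on $n$. When $n=1$ there are only $O(\log(1/\delta))$ regions, so the result holds for every $p$. Let $n\ge2$, assume the theorem in dimension $d$, and fix $2\le p\le2n/(n-1)$.

\subsection{Graphs}
For $R\ge1$ let $D(R)$ be the least constant in
$$\Big\|\sum_\theta f_\theta\Big\|_p\le D(R)\Big(\sum_\theta\|f_\theta\|_p^2\Big)^{1/2}.$$
Here $\phi$, $\xi_0$ and $H_0$ are arbitrary, the points $\xi_\theta\in\xi_0+\frac1{100}P(\xi_0,H_0)$ are $c$-separated at height $H_0/R$, and $f_\theta$ has spectrum in $\Pi^1(\xi_\theta,H_0/R)$. By \eqref{size}, $D(R)\lesssim R^{d/2}$.

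\begin{prop}\label{graph}
For every $\eps>0$, $D(R)\lesssim_\eps R^\eps$.
\end{prop}

\begin{proof}
We may suppose that $\phi$ is normalised and that $\sum\|f_\theta\|_p^2=1$. Let $R\ge K$, $\delta=1/R$ and $H=1/K$.

Choose a maximal subset $\{\xi_\sigma\}$ of $\{\xi_\theta\}$ which is $(c/100)$-separated at height $H$. Assign each $\theta$ to a $\sigma$ with $\xi_\theta\in\xi_\sigma+cP_\sigma$, and to the cube $\tau$ containing $\nabla\ell_{\xi_\theta}$. Let $g_{\sigma\tau}$ be the sum of the $f_\theta$ assigned to $(\sigma,\tau)$. By Lemma~\ref{slow}, \eqref{height} and \eqref{flat}, its spectrum lies in $\Pi_\sigma^5$.

Apply Lemma~\ref{bn} with $q=p$, and sum $p$th powers over $B$. The definition of $D(R/K)$ applies to each $g_\sigma$ and each $g_{\sigma\tau}$. So Proposition~\ref{narrow}(a), Minkowski's inequality and the bound $\sum_B|\psi_B|^p\lesssim1$ show that the first two terms contribute $O_\eps(K^\eps D(R/K))$.

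For the third term, let $\phi_\tau$ be the maximum of the $\ell_{\xi_\theta}$ with $\theta$ assigned to $\tau$. The spectrum of $g_{\sigma\tau}$ lies within vertical distance $2\delta$ of the graph of $\phi_\tau$. By \eqref{cone}, Proposition~\ref{mult} applies with $a=p/2n$, once $\kappa$ is small in terms of $K$ and $\eps$. It gives
$$\int\prod_j\rho_{\sigma_j\tau_j}^{p/2n}\lesssim_{K,\eps}R^\eps\int\prod_j\big(|g_{\sigma_j\tau_j}|^2*\omega_R\big)^{p/2n}.$$

Let $C$ be a large dimensional constant. By \eqref{size}, $(f_\theta\overline{f_{\theta'}})*\omega_{CR}$ vanishes unless the $2c$-cells of $\xi_\theta$ and $\xi_{\theta'}$ at height $\delta$ meet. For each $\theta$ this happens for $O(1)$ values of $\theta'$. Since $\omega_{CR}\sim\omega_R$, it follows that
$$|g_{\sigma\tau}|^2*\omega_R\lesssim\sum_\theta|f_\theta|^2*\omega_R,$$
and the right-hand side has $L^{p/2}$ norm $O(1)$.

Altogether,
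$$D(R)\le C_\eps K^\eps D(R/K)+C_{K,\eps}R^\eps\qquad(R\ge K).$$
Fix $K$ with $C_\eps\le K^\eps$ and iterate, to obtain $D(R)\lesssim_\eps R^{3\eps}$.
\end{proof}

\subsection{Convex bodies}
\begin{proof}[Proof of Theorem~\ref{B}]
By John's theorem we may assume that $\BB\subseteq\Omega\subseteq n\BB$. Only $O(1)$ points have $|\xi_\nu|\le1/2$. Divide the others into $O(1)$ classes by direction. After a rotation, we may assume that they all lie within angle $1/(200n)$ of $-e_n$.

Let the lower boundary of $\Omega$ be the graph of $\phi$. Then $-n\le\phi\le0$ on $\BB$, so $P(0,4n)\supseteq\BB$. Write $\xi_\nu=(\xi'_\nu,\phi(\xi_\nu')+h_\nu)$. We have $\xi'_\nu\in\frac1{100}P(0,4n)$ and $\delta\le h_\nu\le n$. At the cost of a factor $\log(1/\delta)$, we may assume that $h\le h_\nu<2h$ for a fixed $h\le n$.

Put $P_\nu=P(\xi_\nu',4h)$ and $v_\nu=\nabla\ell_{\xi'_\nu}$. For a small dimensional constant $a$,
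$$\{(y,v_\nu\cdot y+s):y\in aP_\nu,\ |s|\le ah\}\subseteq M(\xi_\nu)\subseteq\{(y,v_\nu\cdot y+s):y\in P_\nu,\ |s|\le2h\}.$$
The second inclusion holds because $\Omega$ lies above the graph. For the first, \eqref{flat} shows that the corresponding points lie above the graph. They also lie over $\BB$ and have negative last coordinate, so they belong to $\Omega$.

Thus $f_\nu$ has spectrum in $\Pi^1(\xi'_\nu,4h)$. The regions $\xi_\nu+cM(\xi_\nu)$ are disjoint, have volume $\sim h|P_\nu|$, and lie within vertical distance $O(h)$ of the graph. Comparing volumes shows that each cell $\xi_\nu'+cP_\nu$ meets $O(1)$ others. So the $\xi'_\nu$ split into $O(1)$ sets which are $c$-separated at height $4h$. Apply Proposition~\ref{graph} to each, with $H_0=4n$ and $R=n/h$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
The distance from a vertex $v$ to the convex hull of the other vertices equals its distance to the affine span of some of them. This is the square root of a ratio of positive integer Gram determinants, so it is at least $N^{-C}$, with $C=C(n)$. Hence there is a unit vector $e$ such that $|x-v|\lesssim N^{C+1}\,e\cdot(v-x)$ for all $x$ in the polytope.

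Let $\Omega$ be the open $r$-neighbourhood of the polytope. The last inequality gives $r\BB\subseteq M(v)\subseteq C'N^{C+1}r\BB$. If $r$ is a small multiple of $N^{-C-1}$, these regions are disjoint. Apply Theorem~\ref{B} to the functions $a_ve^{iv\cdot x}\psi(x/T)$, and let $T\to\infty$.
\end{proof}

\section{Affine restriction}\label{sres}

Now $n=3$ and $d=2$. For a convex function $\phi$ put ${\rm d}\lambda=(\det D^2\phi)^{1/4}{\rm d}\xi$, and
$$\cE u(x,t)=\int e^{i(x\cdot\xi+t\phi(\xi))}u(\xi)\,{\rm d}\xi,\qquad Ef=\cE\big(f(\det D^2\phi)^{1/4}\big).$$
We use the standard inequality $\int_F\det D^2\phi\le|\partial\phi(F)|$. When $\phi$ is normalised and $F\subseteq U_0$, it combines with H\"older's inequality to give
\begin{equation}\label{hold}
\lambda(F)\lesssim|\partial\phi(F)|^{1/4}\lesssim1,\qquad\int_F(\det D^2\phi)^{1/2}\,{\rm d}\xi\lesssim\lambda(F)^{2/3}.
\end{equation}

\subsection{A global trilinear estimate}
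We first remove the factor $R^\eps$ from the broad term, using Tao's method of sparse balls \cite{Ta}. That method needs Fourier decay, which a convex surface may lack. We recover decay by discarding the slopes which are attained on large sets, since these carry little affine measure.

\begin{prop}\label{broad}
Let $0<\eta<1$ and $q>3+\eta$, and let $\kappa$ be small in terms of $K$ and $\eta$. Suppose that $\phi$ is normalised, $F\subseteq\frac1{100}P_0$, and $\tau_1,\tau_2,\tau_3$ are transversal cubes of side $\kappa$. Suppose that $|f_j|\le1_F$ and that $f_j$ vanishes unless $\nabla\phi\in\tau_j$. Then $\rho_j=|Ef_j|^2*\omega$ satisfy
$$\int_{\R^3}(\rho_1\rho_2\rho_3)^{q/6}\lesssim_{K,\eta}\lambda(F)^{q-2-\eta}.$$
\end{prop}

\begin{proof}
Constants may depend on $K$ and $\eta$. Put $L=\lambda(F)$, so that $\rho_j^{1/2}\lesssim L\lesssim1$. Let $X$ be a nonempty set of $N$ points, at mutual distances at least $1$, on which $(\rho_1\rho_2\rho_3)^{1/2}\ge\alpha^3$. It suffices to show that
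\begin{equation}\label{level}
N\lesssim L\alpha^{-3-\eta}.
\end{equation}
Indeed, this bounds the measure of the level set, and we may then integrate over $0<\alpha\lesssim L$.

\medskip\noindent
{\em Sparse balls.} Let $m=m(\eta)$ be a large integer. Put $T=C+N+1/\alpha$, with $C$ a large constant, and $R_k=T^{100^k}$. For $x\in X$ let $n_k(x)=\#(X\cap B(x,R_k))$.

For each $x$ there is $k<m$ with $n_{k+1}(x)\le N^{1/m}n_k(x)$, and at least $N/m$ points share the same $k$. Put $R=R_k$ and $S=R^{100}$. Let $\{x_i\}$ be a maximal subset of those points at mutual distances at least $S$. Then
\begin{equation}\label{sparse}
N/m\le\sum_in_{k+1}(x_i)\le N^{1/m}\sum_in_k(x_i).
\end{equation}

\medskip\noindent
{\em Discarding heavy slopes.} Let $\theta=R^{-40}$, and tile the plane of slopes by squares of side $\theta$. Call a square heavy if $\nabla\phi$ lies within $10\theta$ of it on a subset of $U_0$ of measure more than $\theta^{1/2}$. Otherwise call it light.

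There are $O(\theta^{-1/2})$ heavy squares, of total area $O(\theta^{3/2})$. By \eqref{hold}, the set where $\nabla\phi$ lies in a heavy square has $\lambda$-measure $O(R^{-15})$. Let $f_j'$ be $f_j$ with this set removed, and define $\rho'_j$ accordingly. On $X$ we have $\rho_j^{1/2}\gtrsim\alpha^3\ge R^{-3}$, so $\rho'_j\ge\rho_j/4$ there.

\medskip\noindent
{\em Decay.} Let $W_0$ be smooth, with $0\le W_0\le1$ and $|\nabla W_0|\lesssim1/\theta$. Take it equal to $1$ on the light squares and supported within $\theta$ of them. Let $\chi$ be a smooth cutoff supported in $U_0$, with $0\le\chi\le1$ and $\chi=1$ on $\frac1{100}P_0$. Put $W=\chi\,W_0(\nabla\phi)$. We claim that
\begin{equation}\label{decay}
|\cE W(z)|\lesssim\theta^{1/2}+\theta^{-2}|z|^{-1}.
\end{equation}

Write $z=(x,t)$. If $t\ne0$, split $W_0(v)$ smoothly into a part supported in $|v+x/t|\le2\theta$ and a part $W_1$ supported in $|v+x/t|\ge\theta$. If $t=0$, take $W_1=W_0$. The first part contributes at most $\theta^{1/2}$, by the definition of a light square.

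For $|v|\le3$ in the support of $W_1$ we have $|x+tv|\gtrsim\theta|z|$. So for $|v|\le3$ the vector field
$$V(v)=W_1(v)\,\frac{x+tv}{|x+tv|^2}$$
and its first derivatives are $O(\theta^{-2}|z|^{-1})$. For smooth $\phi$, one integration by parts bounds the contribution of $W_1$ by
$$\int|{\rm div}(\chi\,V(\nabla\phi))|\lesssim\theta^{-2}|z|^{-1}\Big(1+\int_{{\rm supp}\,\chi}{\rm tr}\,D^2\phi\Big)\lesssim\theta^{-2}|z|^{-1}.$$
The same bound follows for general $\phi$ by mollification, since the gradients converge almost everywhere. This proves \eqref{decay}.

\medskip\noindent
{\em Orthogonality.} Define $T_iu=R\,\omega_R(x_i-\cdot)^{1/2}\,\cE u$. By Plancherel's theorem at fixed $t$, these operators are uniformly bounded from $L^2(U_0)$ to $L^2(\R^3)$. For $i\ne i'$, \eqref{decay} and the decay of $\omega$ bound the Hilbert--Schmidt norm of $T_iWT_{i'}^*$ by
$$CR^2\big(R^{-20}+(R/S)^{1/2}\big)\lesssim1/N.$$

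The function $u_j=f_j'(\det D^2\phi)^{1/4}$ vanishes unless $W=1$. So Schur's test and \eqref{hold} give
$$\sum_i\|T_iu_j\|_2^2\lesssim\|u_j\|_2^2\lesssim L^{2/3}.$$

Now use \eqref{harn}, \eqref{cone} and \eqref{m2}, with $a=1/2$ and $\eps=100^{-m}/m$. We obtain
$$n_k(x_i)\,\alpha^3\lesssim\int_{B(x_i,2R)}(\rho_1'\rho_2'\rho_3')^{1/2}\lesssim T^{1/m}\prod_{j=1}^3\|T_iu_j\|_2.$$
Sum over $i$, and use H\"older's inequality and \eqref{sparse}. This gives $N^{1-1/m}\alpha^3\lesssim T^{1/m}L$. Since $T\lesssim N/\alpha$ and $L\lesssim1$, \eqref{level} follows when $m$ is large.
\end{proof}

\subsection{The linear estimate}
\begin{prop}\label{lin}
Suppose either that $\beta=0$ and $7/2<q\le4$, or that $\beta=1/2$ and $4<q<\infty$. Let $P=P(\xi_0,H_0)$ be a section of a convex function, and put $a=(H_0|P|)^{1/2}$. If $F\subseteq\xi_0+\frac1{100}P$ and $|f|\le1_F$, then
\begin{equation}\label{claim}
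\|Ef\|_q\le C_q\,a^{1-2/q-\beta}\lambda(F)^\beta.
\end{equation}
\end{prop}

\begin{proof}
Let $A(R)$ be the best constant in \eqref{claim} when the left-hand side is taken with the weight $w=(1+H_0|t|/R)^{-2}$. It suffices to bound $A(R)$ uniformly for large $R$.

Under the substitutions $\xi=\xi_0+\Gamma\tilde\xi$ and $\phi=H_0\tilde\phi+\text{affine}$, both $\lambda$ and $a$ acquire the factor $j=(H_0|\det\Gamma|)^{1/2}$. The norm acquires the factor $j^{1-2/q}$. So we may assume that $\phi$ is normalised, and then $a\sim1$. By Plancherel's theorem and \eqref{hold},
$$\int|Ef|^qw\lesssim R\,\lambda(F)^{q-4/3}\lesssim R\,\lambda(F)^{\beta q}.$$
Thus $A=A(R)$ is finite.

\medskip\noindent
Let $R\ge K$ and $H=1/K$. Choose a maximal $(c/100)$-separated subset $\{\xi_\sigma\}$ of $F$ at height $H$. Partition $F$ into sets $F_\sigma\subseteq\xi_\sigma+cP_\sigma$, and put
$$g_{\sigma\tau}=E\big(f1_{F_\sigma}1_\tau(\nabla\phi)\big),\qquad a_\sigma=(H|P_\sigma|)^{1/2}\lesssim K^{-1/2}.$$
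Since $w\le(1+H|t|/R)^{-2}$, the definition of $A$ gives
\begin{equation}\label{ind}
\|g_\sigma\|_{L^q(w)},\ \|g_{\sigma\tau}\|_{L^q(w)}\le A\,a_\sigma^{1-2/q-\beta}\lambda(F_\sigma)^\beta.
\end{equation}
By Proposition~\ref{narrow}(b),
\begin{equation}\label{sums}
\sum_\sigma a_\sigma\lesssim\log K,\qquad\sum_{\sigma\in\cS_B}a_\sigma^\gamma\lesssim K^{-(\gamma-2/3)/2}\log^2K\quad(\gamma>2/3).
\end{equation}

Take $q$th powers in Lemma~\ref{bn}, multiply by $w(x_B)$ and sum over $B$. Note that $w\lesssim w(x_B)$ on $B$, and that $\sum_Bw(x_B)|\psi_B|^q\lesssim w$. By \eqref{ind}, the second term of the lemma contributes $O(J^{1-q}A^q\lambda(F)^{\beta q})$. For the third, fix $\eta>0$ with $q>3+\eta$ and $q-2-\eta\ge\beta q$. By Proposition~\ref{broad} this term contributes $O_K(\lambda(F)^{\beta q})$.

It remains to estimate the first term. Write $b_\sigma=\|\psi_Bg_\sigma\|_q$.

\medskip\noindent
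{\em The case $\beta=0$.} Put $\gamma=2(q-3)/(q-2)$. This exceeds $2/3$ precisely because $q>7/2$. Proposition~\ref{narrow}(a) and H\"older's inequality give
$$\Big\|\sum_{\sigma\in\cS_B}\psi_Bg_\sigma\Big\|_q^q\lesssim_\eps K^\eps\Big(\sum_{\sigma\in\cS_B}a_\sigma^\gamma\Big)^{q/2-1}\sum_\sigma a_\sigma^{3-q}\,b_\sigma^q.$$
By \eqref{ind}, the weighted sum over $B$ of the last factor is $\lesssim A^q\sum_\sigma a_\sigma$. So by \eqref{sums} the total contribution is $O(K^{-\mu}A^q)$ for some $\mu>0$, if $\eps$ is small.

\medskip\noindent
{\em The case $\beta=1/2$.} Put $s=1/2-2/q$ and $1/r=1/2+s$. Let $m_\sigma$ be a Fourier multiplier equal to $1$ on $\Pi^6_\sigma$ and supported in $\Pi_\sigma^{12}$. By John's theorem we may take its kernel to have $L^1$ norm $O(1)$.

The operator $(h_\sigma)\mapsto\sum_{\cS_B}m_\sigma(D)h_\sigma$ maps $\ell^2(L^4)$ to $L^4$ with norm $O_\eps(K^\eps)$, by Proposition~\ref{narrow}(a). It also maps $\ell^1(L^\infty)$ to $L^\infty$ with norm $O(1)$. Interpolation and H\"older's inequality give
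$$\Big\|\sum_{\sigma\in\cS_B}\psi_Bg_\sigma\Big\|_q\lesssim_\eps K^\eps\Big(\sum_{\sigma\in\cS_B}b_\sigma^r\Big)^{1/r}\le K^\eps\Big(\sum_{\sigma\in\cS_B}a_\sigma\Big)^s\Big(\sum_\sigma a_\sigma^{-2s}b_\sigma^2\Big)^{1/2}.$$
Now use \eqref{sums} with $\gamma=1$, Minkowski's inequality in $B$, and \eqref{ind}. The total contribution is $O(K^{-\mu}A^q\lambda(F)^{q/2})$ for some $\mu>0$.

\medskip\noindent
In both cases $A^q\le C(K^{-\mu}+K^{1-q})A^q+C_K$, with $C$ independent of $K$ and both constants independent of $R$. Taking $K$ large completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Since $|\Omega|=1$, an affine map of determinant $\sim1$ puts $\Omega$ in the position $\BB\subseteq\Omega\subseteq3\BB$. This changes both sides of \eqref{ext} by bounded factors. As in Section~\ref{sdec}, the boundary is then covered by $O(1)$ rotated graphs over sets $\frac1{100}P(0,12)$, and for each of them $a\sim1$.

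Proposition~\ref{lin} now gives \eqref{ext} for $p=\infty$ and $7/2<q\le4$. It also gives the bound $L^{2,1}\to L^q$ for all $q>4$. Real interpolation with the trivial bound $L^1\to L^\infty$, together with $\lambda(\partial\Omega)\lesssim1$, gives \eqref{ext} for $1<p\le2$ and $q>2p'$. The Riesz--Thorin theorem supplies the remaining exponents.
\end{proof}

\section{Appendix: Why the slopes must be localised}

In Proposition~\ref{mult} the aperture $\kappa_0$ has to be small. Convexity lets us arrange this by cutting up the set of slopes. For general Lipschitz surfaces, transversality is no substitute.

\begin{prop}
There are Lipschitz functions $\phi_1,\phi_2,\phi_3$ on $\R^2$ and segments $I_1,I_2,I_3$ with the following properties. We have $\nabla\phi_j\in I_j$ almost everywhere, and no line meets all three segments, so the graphs are uniformly transversal. Nevertheless \eqref{mr}, with $n=3$ and $f_j$ supported in a fixed ball, fails for some $\eps>0$.
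\end{prop}

\begin{proof}
Let $\zeta_1,\zeta_2,\zeta_3$ be unit vectors in $\R^2$ with sum zero, indexed modulo $3$. Put $z_j=e^{i\zeta_j\cdot x}$, $Z=z_1+z_2+z_3$ and $g_j=1+s(z_{j+1}+z_{j+2})$. Since $z_1z_2z_3=1$, for small real $s$ we have
$$(g_1g_2g_3)^{1/2}=1+sZ+\tfrac12s^2\bar Z-\tfrac12s^3+O(s^4).$$
So $G=|g_1g_2g_3|$ has mean $\bar G=1+3s^2-s^3+O(s^4)$ over a period. Fix a small $s<0$ for which $\bar G>(1+2s^2)^{3/2}$.

The segments $[\zeta_{j+1},-\zeta_{j+2}]$ are alternate sides of a regular hexagon, so no line meets all three. Rotate them through a right angle and lengthen them slightly, keeping this property. Call the results $I_j=\{b_j+rt_j:|r|\le1\}$. Each of the vectors $\zeta=\zeta_{j+1},\ \zeta_{j+2},\ \zeta_{j+1}-\zeta_{j+2}$ is orthogonal to an interior point of $I_j$. Hence $|b_j\cdot\zeta|<|t_j\cdot\zeta|$ for these vectors.

Let $L$ be a large integer, and let $Y_j$ be the set of sums $\sum_{k\ge0}L^{-k}y_k$ with $y_k\in\{0,\zeta_{j+1},\zeta_{j+2}\}$. All differences $\zeta$ of points of $Y_j$ then satisfy $|b_j\cdot\zeta|\le|t_j\cdot\zeta|$. Define $h_j(t_j\cdot y)=-b_j\cdot y$ for $y\in Y_j$. Extend $h_j$ linearly across the gaps, and by constants at the ends. Put
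$$\phi_j(\xi)=b_j\cdot\xi+h_j(t_j\cdot\xi).$$
Then $\nabla\phi_j\in I_j$ almost everywhere.

Fix $m$. Let $Q_j$ be a square of side $\eta L^{-m}$, with $\eta$ small, which meets $L^{-m}\BB$ and on which $t_j\cdot\xi$ lies in the convex hull of $t_j\cdot L^{-m}Y_j$. By self-similarity, $\phi_j(y+\xi)=\phi_j(\xi)$ for $\xi\in Q_j$ whenever $y$ is a sum with only the terms $k<m$.

Let $p_j(x)=\prod_{k<m}g_j(L^{-k}x)=\sum_ya_ye^{iy\cdot x}$ and $f_j=\sum_ya_y1_{y+Q_j}$. Then
$$\cE_jf_j=p_j\,\cE_j1_{Q_j},\qquad\|f_j\|_2^2=|Q_j|(1+2s^2)^m.$$
Take $R=CL^m$, so that $B_R$ contains many periods of the $p_j$. If $\eta$ is small, then $|\cE_j1_{Q_j}|\ge|Q_j|/2$ on $B_R$.

Since $G$ is Lipschitz, integrating out one scale at a time shows that $|p_1p_2p_3|$ has mean at least $(\bar G-C/L)^m$. Therefore
$$\int_{B_R}\prod_j|\cE_jf_j|\gtrsim\Big(\frac{\bar G-C/L}{(1+2s^2)^{3/2}}\Big)^m\prod_j\|f_j\|_2,$$
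with a constant independent of $m$. For large $L$, the factor on the right grows like a positive power of $R$.
\end{proof}

\end{document}
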